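\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\title{Hamiltonian flows as limits of Bernoulli flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
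We construct smooth Hamiltonian plugs whose entrance-exit maps are discontinuous and piecewise affine. Our main result is that the flow on any compact connected regular energy level of dimension at least three is a limit of smooth Hamiltonian flows which are Bernoulli and have non-zero Lyapunov exponents. The approximating levels are uniformly bi-Lipschitz images of the given one, they coincide with it outside sets of small measure, and their trajectories converge in mean to the given trajectories. This is a smooth Hamiltonian counterpart of the density statement in the theorem of Oxtoby and Ulam.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $(M,\om)$ be a symplectic manifold of dimension $2n+2\geq 4$ and let $H:M\to\R$ be a smooth function. By an \emph{energy level} we mean a compact connected component $\Sigma$ of $\{H=0\}$ on which $dH\neq0$. The Hamiltonian flow $\varphi_H^t$ preserves the Liouville measure $\mu$ on $\Sigma$, and the ergodic hypothesis is the assertion that this measure is ergodic.

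Oxtoby and Ulam \cite{OU41} proved that ergodicity is dense, and even generic, among volume preserving homeomorphisms. Their perturbations are neither smooth nor Hamiltonian. For Hamiltonian flows the analogous statement is false in the $C^\infty$-topology, because KAM tori persist, see \cite{MM74}. This leaves the question whether every Hamiltonian flow can be approximated by smooth ergodic Hamiltonian flows in a weaker sense, one which still remembers the trajectories and the geometry of the energy level. In this article we give a positive answer. Distances and norms refer to an auxiliary Riemannian metric on $M$.

\begin{theorem}\label{thm:main}
For every energy level $\Sigma$ there is a constant $C$ with the following property. For all small $\delta>0$ there exist a smooth function $H_\delta$ on $M$ and a diffeomorphism $\Psi_\delta$ of $M$, isotopic to the identity, such that:
\begin{enumerate}
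\item $\Sigma_\delta=\Psi_\delta(\Sigma)$ is an energy level of $H_\delta$. The flow of $H_\delta$ on $\Sigma_\delta$ is Bernoulli for the Liouville measure, and has $n$ positive and $n$ negative Lyapunov exponents.
\item $H_\delta=H$ and $\Psi_\delta=\mathrm{id}$ outside a compact set of volume $\leq C\delta^2$, which lies within $C\delta$ of $\Sigma$ and meets $\Sigma$ in a set of measure $\leq C\delta$. The maps $\Psi_\delta^{\pm1}$ are $C$-Lipschitz and move points by at most $C\delta$. Moreover $|dH_\delta|\geq 1/C$ on $\Sigma_\delta$, and
$$\|H_\delta-H\|_{C^k}\leq C\delta^{1-k},\qquad k=0,1,2.$$
\item For every $T>0$ there is a constant $C_T$, independent of $\delta$, such that
$$\int_\Sigma\ \sup_{|t|\leq T}\dist\big(\varphi^t_{H_\delta}(\Psi_\delta(z)),\,\varphi^t_H(z)\big)\,d\mu(z)\leq C_T\,\delta .$$
\end{enumerate}
\end{theorem}

By (2), the embeddings $\Psi_\delta|_\Sigma$ converge to the inclusion in $C^\alpha$ for all $\alpha<1$ and in $W^{1,p}$ for all $p<\infty$. The Hamiltonian vector fields converge in $W^{1,p}(M)$ for all $p<2$. We do not obtain $C^1$-convergence of $H_\delta$. In particular the construction need not preserve the contact type condition, and it does not decide whether every contact manifold carries an ergodic Reeb flow. We also make no claim about the nearby levels of $H_\delta$.

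The known smooth ergodic Hamiltonian flows rely on special geometry. Katok \cite{Ka73} obtained them by perturbing degenerate integrable systems. Ergodic geodesic flows were constructed on $S^2$ by Donnay \cite{Do88}, on all $3$-manifolds by Katok and Burns \cite{KB94}, and recently on products of spheres by Burns, Gedeon and Ruan \cite{BGR26}. Hu, Pesin and Talitskaya \cite{HPT04} constructed Bernoulli flows on all compact manifolds of dimension at least three, but these are only required to preserve volume. There are also generic results in low regularity, such as topological mixing on typical levels of $C^2$ Hamiltonians \cite{BFRV} and ergodicity of $C^1$ volume preserving diffeomorphisms \cite{TL26}. These do not produce smooth ergodic systems. Theorem \ref{thm:main} starts from an arbitrary flow, and so it also determines which manifolds occur.

\begin{cor}\label{cor:top}
A closed connected manifold $N$ of odd dimension at least three is diffeomorphic to an energy level with Bernoulli flow if and only if it admits an almost contact structure.
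\end{cor}

Our tool is a variant of the plugs introduced by Wilson \cite{Wi66}. Ginzburg and Herman adapted plugs to Hamiltonian flows in order to destroy periodic orbits, see \cite{Gi99} and also the recent \cite{S26}. A trajectory which crosses such a plug leaves it exactly as it would have done without the plug. Our plugs instead cut the incoming beam of trajectories into boxes and rearrange the boxes by affine maps. The flow is smooth, and the discontinuities come from trapped trajectories, as they do for the focusing caps of \cite{Do88}. Trapping normally causes an unbounded shear near the discontinuity, and the main point is to cancel this shear exactly. We then insert many small baker's maps along the given flow.

\subsection{Summary of sections}
In Section \ref{sec:levels} we fix conventions and state the results of Katok and of Pesin that we need.

In Section \ref{sec:plugs} we define plugs and construct the basic models.

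In Section \ref{sec:operations} we discuss operations on plugs and use them to realize the baker's map.

In Section \ref{sec:baker} we introduce baker systems, a class of piecewise smooth hyperbolic maps, and prove that they are ergodic.

In Section \ref{sec:proof} we deform an arbitrary energy level so that its return map becomes a baker system, and prove Theorem \ref{thm:main} and Corollary \ref{cor:top}.

\section{Energy levels and their flows}\label{sec:levels}

\subsection{Flow boxes}
We define the Hamiltonian field by $\iota_{X_H}\om=dH$. We use coordinates $(x,t,h)$ on $\R^{2n+2}=\R^{2n}\times\R^2$, with the form $\om_0+dt\wedge dh$, so that $X_h=\p/\p t$. Multiplying $H$ by a positive function changes the flow on $\Sigma$ by a reparametrization.

A disc $D\subset\Sigma$ transverse to the flow is symplectic, and the holonomy between two such discs preserves the symplectic form. If $D$ is identified with a ball in $\R^{2n}$, then for small $\tau_0$ its inclusion extends to a \emph{flow box}. This is a symplectic embedding of $D\times(-\tau_0,\tau_0)^2$ in which $H=h$. The next lemma is standard, compare \cite{BW72}.

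\begin{lemma}\label{lm:discs}
There exist $\tau>0$ and finitely many disjoint transverse discs $D_j\subset\Sigma$, each symplectically identified with a closed ball, and smaller concentric balls $D_j'\subset D_j$, such that:
\begin{enumerate}
\item every orbit segment of length $\tau$ meets $\bigcup_j D'_j$;
\item no orbit segment of length $10\tau$ meets the same $D_j$ twice.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow has no fixed points, so we can take $10\tau$ smaller than all its periods. Then every point lies on a disc satisfying (2). Choose finitely many such discs so that the images of the smaller balls under the flow for $|t|<\tau/4$ cover $\Sigma$. We make them disjoint one at a time. Cover the next smaller ball by finitely many tiny balls, and move these by the flow for distinct times less than $\tau/4$, chosen so that they avoid the previous discs.
\end{proof}

\subsection{Embeddings of convex sets}
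We will use the following form of the extension after restriction principle, see \cite{Sc05}.

\begin{lemma}\label{lm:extension}
Let $N_1,\dots,N_k\subset\R^{2n}$ be compact convex sets. Let $(e_i)$ and $(e_i')$ be two families of symplectic embeddings of neighborhoods of the $N_i$ into $\R^{2n}$, each family having disjoint images. Then there is a compactly supported Hamiltonian diffeomorphism $g$ with $g\circ e_i=e_i'$ on $N_i$ for all $i$.
\end{lemma}

\begin{proof}
Assume $0\in N_i$. The embeddings $\lambda e_i(\cdot/\lambda)$ have disjoint images for all $\lambda\geq1$. For large $\lambda$ they are almost affine and far apart. Hence the two families are connected by a path of such families. As the $N_i$ are contractible, this path extends to a Hamiltonian isotopy.
\end{proof}

\subsection{Two results from smooth ergodic theory}

\begin{theorem}[Katok, \cite{Ka73}]\label{thm:katok}
For $n\geq1$ there is a smoothly embedded closed ball in $\R^{2n+2}$ whose boundary is an energy level with ergodic flow.
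\end{theorem}

Katok's examples are small perturbations of ellipsoids.

\begin{theorem}[Pesin, \cite{Pe77}; see also \cite{OW98}]\label{thm:pesin}
Suppose that a smooth flow without fixed points on a closed manifold preserves a smooth volume and is weakly mixing. If all its Lyapunov exponents other than the one along the flow are non-zero, then it is Bernoulli.
\end{theorem}

\section{Plugs}\label{sec:plugs}

\subsection{Definition of a plug}
Let $\Sigma_0=\{h=0\}\subset\R^{2n+2}$.

\begin{definition}\label{def:plug}
Let $\Psi$ be the end of a compactly supported smooth isotopy of $\R^{2n+2}$. We equip the hypersurface $\Pi=\Psi(\Sigma_0)$ with the flow of $h\circ\Psi^{-1}$. We call $\Pi$ a \emph{plug} if almost every point of $\Pi$ lies on a trajectory which comes from $t=-\infty$ and goes to $t=+\infty$.
\end{definition}

Along such a trajectory the coordinate $x$ takes a constant value $x_-$ in the far past and a constant value $x_+$ in the far future. The \emph{transition map} $x_-\mapsto x_+$ is a volume preserving bijection of $\R^{2n}$ modulo null sets. We denote by $\fG$ the set of all transition maps of plugs, and identify maps which agree almost everywhere.

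\begin{remark}
The definition allows trapped and periodic trajectories, as long as they form a null set. It excludes bounded invariant sets of positive measure, which would obstruct ergodicity.
\end{remark}

\begin{example}[Graphs]\label{ex:graph}
Let $G(x,t)$ be smooth and compactly supported, and let $\psi_t$ be the flow of the time-dependent Hamiltonian $-G$. The map
$$(x,t,h)\mapsto\big(\psi_t(x),\,t,\,h+G(\psi_t(x),t)\big)$$
is a symplectomorphism which takes $\Sigma_0$ to the graph $\{h=G\}$. This graph is a plug, with trajectories $x(t)=\psi_t(x)$. Hence $\fG$ contains all compactly supported Hamiltonian diffeomorphisms.
\end{example}

\subsection{Concatenation, reflection and rescaling}

\begin{lemma}\label{lm:group}
$\fG$ is a group. It is normalized by the maps $x\mapsto v+\delta Lx$, where $v\in\R^{2n}$, $\delta>0$ and $L\in \mathrm{Sp}(2n)$.
\end{lemma}

\begin{proof}
Placing two plugs one after the other along the $t$-axis composes their transition maps. The symplectomorphism $(x,t,h)\mapsto(x,-t,-h)$ exchanges the entrance and the exit of a plug, and so inverts its transition map. This is Wilson's mirror construction. For the last claim apply the conformally symplectic map $(x,t,h)\mapsto(v+\delta Lx,\delta t,\delta h)$.
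\end{proof}

\subsection{Singular twists}
The graph of a continuous function can be a smooth hypersurface even when the function is not smooth. We use this to realize unbounded shears.

\begin{lemma}\label{lm:twist}
Let $f\in C_c^\infty(\R^{2n})$ have $1$ as a regular value. Let $S:\R\to\R$ be smooth away from $1$, with $S(0)=0$, and suppose that near $1$
$$S(a)=S_0(a)+S_1(a)\,(a-1)\log|a-1|$$
with $S_0,S_1$ smooth. Then for every $\varrho>0$ the map
$$x\mapsto \varphi_f^{\,\varrho S'(f(x))}(x)$$
belongs to $\fG$. Given an interval $I$, the plug and its isotopy to $\Sigma_0$ can be chosen to differ from $\Sigma_0$ only inside $\operatorname{supp}f\times I\times[-C\varrho,C\varrho]$, with $C$ independent of $\varrho$.
\end{lemma}

\begin{proof}
Choose a smooth function $\alpha:\R\to\R$ with $\alpha'(s)>0$ for $s\neq0$, such that $\alpha(s)=1+s$ for $|s|\geq\frac12$ and $\alpha(s)=1+\operatorname{sign}(s)e^{-1/|s|}$ near $0$. Then $\sigma=S\circ\alpha$ is smooth, with $\sigma'(0)=0$ and $\sigma(-1)=0$. Choose a smooth compactly supported $\gamma:\R\to[0,1]$ equal to $1$ on some interval $J$, and set
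$$\alpha_t(s)=(1-\gamma(t))(1+s)+\gamma(t)\alpha(s).$$
Each $\alpha_t$ is an increasing homeomorphism of $\R$. Its derivative vanishes only when $s=0$ and $\gamma(t)=1$.

Let $\eta(s,t)$ be a smooth function which vanishes for $s=-1$ and for $t\notin\operatorname{supp}\gamma$, and suppose that $\p_s\eta(0,t)\neq0$ whenever $\gamma(t)=1$. Consider the continuous graph
$$\Pi_\eta=\big\{h=\eta\big(\alpha_t^{-1}(f(x)),\,t\big)\big\}.$$
It is a smooth graph except at the points where $f=1$ and $\gamma=1$. Near such a point we can solve $h=\eta(s,t)$ for $s=s(t,h)$. There $\Pi_\eta$ is given by the equation $f(x)=\alpha_t(s(t,h))$, which is regular because $df\neq0$. So $\Pi_\eta$ is a smooth hypersurface. Replacing $\gamma$ by $\lambda\gamma$ in the definition of $\alpha_t$, for $\lambda\in[0,1]$, the same argument gives a smooth isotopy from $\Pi_\eta$ to a smooth graph, and hence to $\Sigma_0$.

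The function $f$ is constant along the trajectories in $\{f\neq1\}$, and $t$ increases along them from $-\infty$ to $+\infty$. Thus $\Pi_\eta$ is a plug. As in Example \ref{ex:graph}, its transition map is the flow of $f$ for time $-A_\eta'(f(x))$, where
$$A_\eta(a)=\int\eta(\alpha_t^{-1}(a),t)\,dt.$$
Choose a smooth function $\nu$ supported in $J$ with $\int\nu=1$, and take
$$\eta_1=\varrho(1+s)\gamma(t),\qquad \eta_2=-\eta_1-\varrho\,\sigma(s)\nu(t).$$
Both functions satisfy our conditions, and $A_{\eta_1}+A_{\eta_2}=-\varrho S$. The concatenation of $\Pi_{\eta_1}$ and $\Pi_{\eta_2}$ is the required plug, provided that the support of $\gamma$ is short enough for two copies to fit in $I$.
\end{proof}

\section{Operations on plugs}\label{sec:operations}

\subsection{Connected sum with an ergodic sphere}\label{sec:sum}
Take the ball of Theorem \ref{thm:katok} and translate it so that $h$ attains its minimum on it at the origin. Near the origin its boundary is the graph of a non-negative function of $(x,t)$. Cutting this function off in a small neighborhood gives a function $G$ such that the ball lies in $\{h\geq G\}$. Apply the inverse of the symplectomorphism in Example \ref{ex:graph}, and then translate by $1$ in the $h$-direction.

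We obtain a smoothly embedded ball $\cE\subset\{h\geq1\}$ with ergodic boundary. It coincides with $\{h\geq1\}$ inside a box $D\times(-r,r)\times(1-r,1+r)$, where $D\subset\R^{2n}$ is an open ball. Let $k:D\to D$ be the first return map of the flow on $\p\cE$ to $D\times\{(0,1)\}$. For a set $A\subset D$, let $k_A$ be the map of $\R^{2n}$ which is the first return map of $k$ on $A$ and the identity outside $A$.

\begin{prop}\label{prop:induced}
If $A\subset D$ is a smoothly embedded closed ball, then $k_A\in\fG$.
\end{prop}

\begin{proof}
Choose a smooth function $f\geq0$ with compact support in $D$ such that $A=\{f\geq1\}$. We take $f$ radial in suitable smooth coordinates, with negative radial derivative wherever $0<f<\max f$. Choose an even smooth function $\beta_0\geq0$ supported in $(-1,1)$, equal to $1-t^2$ near $0$, with $\beta_0'\neq0$ wherever $0<\beta_0<1$ and with maximum only at $0$. For small $\varrho<r/2$ set
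$$\beta(t)=\beta_0(t/\varrho),\qquad K=h^2+f(x)\beta(t),$$
and consider the domain
$$\Omega=\{h\leq-1\}\ \cup\ \cE\ \cup\ \big\{x\in D,\ |t|<r,\ |h|\leq1,\ K\geq1\big\}.$$

A critical point of $K$ on $\{K=1\}$ would have $h=0$, $t=0$, $f=1$ and $df=0$, which is impossible. So $\p\Omega$ is smooth. For $|h|<1$ the slice $\{f\beta\geq1-h^2\}$ is a star-shaped ball in the chosen coordinates. Thus $\Omega$ is the union of a half-space and a ball, joined by a $1$-handle. It follows that $\p\Omega$ is isotopic to $\{h=-1\}$ with compact support.

Near the handle the flow on $\p\Omega$ is, up to reparametrization, that of $-K$:
$$\dot t=-2h,\qquad \dot h=f\beta',\qquad \dot x=-\beta X_f .$$
Hence $a=f(x)$ is constant, and $(t,h)$ moves along the curve $h^2+a\beta(t)=1$. Trajectories arrive along the lower sheet from the left and along the upper sheet from the right. If $a<1$ they continue on the same sheet. If $a>1$ they turn around and leave along the other sheet.

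Since $\beta$ is even, in all four cases $x$ is moved by the flow of $f$ for the time
$$-\int_{\{a\beta<1\}}\frac{\beta\,dt}{2\sqrt{1-a\beta}}=\varrho S'(a),\qquad\text{where}\quad S(a)=\int\Big(\sqrt{(1-a\beta_0)_+}-1\Big)dt .$$
The function $S$ is smooth for $a\neq1$, and $S(0)=0$. For $a$ near $1$ the contribution of $\{|t|\geq t_0\}$ to $S$ is smooth. With $c=(1-a)/a$ and $t_0$ small, the contribution of $[-t_0,t_0]$ is
$$\sqrt a\,\Big(t_0\sqrt{t_0^2+c}+c\log\big(t_0+\sqrt{t_0^2+c}\,\big)-\frac c2\log|c|\Big)-2t_0 .$$
Therefore Lemma \ref{lm:twist} applies to $-S$. For small $\varrho$ we can insert a copy of the resulting plug in each of the two outgoing sheets, in the region $r/2<|t|<r$. This does not change the isotopy class of the hypersurface.

After the insertion, a passage through the region $|t|<r$ preserves $x$. The trajectory changes sheets if $x\in A$ and keeps its sheet if $x\notin A$. A trajectory which leaves along the upper sheet at $x$ follows $\p\cE$ and arrives again at $k(x)$. So a trajectory which comes from $t=-\infty$ with $x\in A$ travels on $\p\cE$ until its first return to $A$, and then goes to $t=+\infty$.

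By ergodicity, almost every trajectory of $\p\cE$ meets $A$ in both directions of time. Hence, after a translation in $h$, our hypersurface is a plug, and its transition map is $k_A$.
\end{proof}

\subsection{Transpositions}
We have no control over the map $k_A$. However, almost all of it cancels when we compare two nearby balls.

\begin{lemma}\label{lm:swap}
There is a bounded set $E$ with $(0,1)^{2n}\subset E\subset\{x_1\leq1\}$ such that, for every sufficiently long vector $v$, the involution which exchanges $E$ and $E+v$ by translation and fixes all other points belongs to $\fG$.
\end{lemma}

\begin{proof}
The map $k$ is a local symplectomorphism near almost every point, and by ergodicity it is not the identity. Choose such a point $y$ with $k(y)\neq y$. Choose an embedded ball $A\subset D$ which contains $k(y)$ in its interior and coincides near $y$ with the half-space $\{x_1\leq y_1\}$. Let $N$ be a round ball around $y$, so small that this description of $A$ holds in $N$, that $k$ embeds $N$ in $A$, and that $k(N)\cap N=\varnothing$.

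Push $\p A$ outwards inside $N$ by a small bump with a flat top. We obtain an embedded ball $A'\supset A$ such that $E=A'\setminus A$ lies below the plane of the top and contains an open cube with a facet in that plane.

We claim that $k_{A'}\circ k_A^{-1}$ equals $k$ on $E$, equals $k^{-1}$ on $k(E)$, and is the identity elsewhere. Since $k(E)\subset A$, every visit of a $k$-orbit to $E$ is immediately followed by a visit to $A$. Thus there is at most one visit to $E$ between two consecutive visits to $A$. If $x\in A\setminus k(E)$, there is none between $k_A^{-1}(x)$ and $x$, so $x$ is fixed. If $x\in k(E)$, the point of $A'$ which follows $k_A^{-1}(x)$ is $k^{-1}(x)$. If $x\in E$, then $k_A^{-1}(x)=x$ and $k_{A'}(x)=k(x)$. This proves the claim.

By Proposition \ref{prop:induced} this involution lies in $\fG$. Using Lemma \ref{lm:extension}, conjugate it by a Hamiltonian diffeomorphism $g$ such that $g|_N$ is the identity and $g\circ k|_N$ is a prescribed long translation. Finally translate and rescale, using Lemma \ref{lm:group}.
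\end{proof}

\subsection{Passing to cubes}
The set $E$ has one flat side. We obtain a cube by intersecting several such sets, with the commutator trick familiar from Barrington's theorem \cite{Ba89}.

\begin{lemma}\label{lm:cubes}
Let $e_1,\dots,e_4$ be affine symplectic embeddings of a cube $P=[0,c]^{2n}$ with disjoint images. Then $\fG$ contains the involution which exchanges $e_1(x)$ with $e_2(x)$ and $e_3(x)$ with $e_4(x)$ for all $x\in P$, and fixes all other points.
\end{lemma}

\begin{proof}
By Lemmas \ref{lm:extension} and \ref{lm:group} we may assume that $c=1$, and that the $e_i$ are translations by the first four of five vectors $v_1,\dots,v_5$ which are far apart. The affine symplectic symmetries of $P$ act transitively on its facets. Hence there are sets $E_1,\dots,E_{4n}$ which satisfy the conclusion of Lemma \ref{lm:swap} and whose intersection is $P$, up to a null set.

For a permutation $\pi\in S_5$ and a set $B\subset\bigcup_lE_l$, let $\pi_B$ be the map which permutes the translates $B+v_1,\dots,B+v_5$ according to $\pi$ and fixes all other points. Transpositions generate $S_5$, so $\pi_{E_l}\in\fG$ for all $\pi$ and $l$. We have
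$$[\pi_B,\pi'_{B'}]=[\pi,\pi']_{B\cap B'} .$$
The alternating group $A_5$ is perfect. By induction on $l$ it follows that $\pi_{E_1\cap\dots\cap E_l}\in\fG$ for all $\pi\in A_5$. Take $l=4n$ and $\pi=(12)(34)$.
\end{proof}

\subsection{Baker plugs}
Write $x=(u,s)\in\R^n\times\R^n$, with $\om_0=\sum du_a\wedge ds_a$. For an integer $\Lambda\geq2$ and $w\in\{0,\dots,\Lambda-1\}^n$ set
$$b_w(u,s)=\Big(\Lambda u-w,\ \frac{s+w}\Lambda\Big).$$
The \emph{baker's map} $b$ of the unit cube equals $b_w$ on the strip $P_w=\{\lfloor\Lambda u\rfloor=w\}$. Its inverse is given by the same formulas with $u$ and $s$ exchanged.

Fix four disjoint translates $Q^1,\dots,Q^4$ of the closed unit cube, with $Q^1$ centered at the origin.

\begin{prop}\label{prop:baker-plug}
For every $\Lambda$ there is a plug whose transition map is $b$ on $Q^1$ and $Q^3$, is $b^{-1}$ on $Q^2$ and $Q^4$, and is the identity elsewhere.
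\end{prop}

\begin{proof}
The closure of each strip is an affine symplectic image of a cube. By Lemma \ref{lm:cubes} we can exchange $P_w\subset Q^1$ with $b_w(P_w)\subset Q^2$ by means of $b_w$, while doing the same for $Q^3$ and $Q^4$. The product of these involutions over all $w$ maps $Q^1\to Q^2$ and $Q^3\to Q^4$ by $b$, and maps them back by $b^{-1}$. Compose it with the involution which exchanges $Q^1$ with $Q^2$ and $Q^3$ with $Q^4$ by translation.
\end{proof}

We call this a \emph{baker plug}. From now on we exchange the names of $u$ and $s$ on $Q^2$ and $Q^4$, so that the transition map is $b$ on each of the four cubes.

\section{Baker systems}\label{sec:baker}

\subsection{Definition of a baker system}
Let $X$ be a finite disjoint union of copies $Q_i$ of the unit cube in $\R^n\times\R^n$, with coordinates $(u,s)$ and Lebesgue measure $m$.

\begin{definition}\label{def:regular}
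Let $K\geq1$ and $\eps>0$. A measure preserving bijection $R$ of $X$, modulo null sets, is \emph{$(K,\eps)$-regular} if the following holds for each $i$.
\begin{enumerate}
\item There are at most $K$ smooth functions $\ell:\R^{2n}\to\R$, called \emph{cuts}. On each \emph{cell}, i.e.\ each subset of $Q_i$ where all the cuts have prescribed non-zero signs, $R$ takes values in a single cube and is the restriction of a smooth map $\phi:\R^{2n}\to\R^{2n}$.
\item Each $\ell$ is $\eps$-close in $C^2(\R^{2n})$ to an affine function $\ell_0$ with $|d\ell_0|\leq K$ and $|\p_u\ell_0|\geq1/K$.
\item Each $\phi$ is $\eps$-close in $C^2(\R^{2n})$ to an affine map $\phi_0$ with $\|(d\phi_0)^{\pm1}\|\leq K$, and the $uu$-block of $d\phi_0$ has an inverse of norm at most $K$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:baker}
A \emph{baker system} with constants $(K,\eps,\Lambda)$ is a map $F=b\circ R\circ b$ of $X$, where $b$ acts on each cube, such that:
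\begin{enumerate}
\item $R$ is $(K,\eps)$-regular, and so is $R^{-1}$ when $u$ and $s$ are exchanged;
\item the graph in which $Q_i$ and $Q_j$ are joined when $m(Q_i\cap R^{-1}Q_j)\geq1/K$ is connected.
\end{enumerate}
\end{definition}

The inverse of a baker system is a baker system, with $u$ and $s$ exchanged. Throughout this section $C$ denotes constants which depend only on $n$ and $K$. We assume that $\eps$ is small and $\Lambda$ is large \emph{in terms of $n$ and $K$ only}. In particular nothing depends on the number of cubes.

We view the iteration of $F$ as an alternating sequence of \emph{steps} $b,\ b\circ R,\ b,\ b\circ R,\dots$, and write $x_k$ for the image of $x$ after $k$ steps. On each of its smooth pieces a step is given by a \emph{branch} $b_w\circ\phi$, where $\phi$ is the identity for the odd steps. A branch is a diffeomorphism of $\R^{2n}$. We add the $2n$ functions $u_a$ and $u_a-1$ to the cuts of every cube.

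\subsection{Growth of horizontal leaves}
The following estimate is a growth lemma for standard families, as in \cite{CM06}. We formulate it with functions of bounded variation, in the manner of Lasota and Yorke \cite{LY73}.

Fix a small $\kappa>0$ depending on $n$ and $K$. A \emph{leaf} is a graph $\{s=g(u)\}$ over $\R^n$ with $|dg|,|d^2g|\leq\kappa$. A \emph{standard family} $\nu$ is a measurable family, indexed by a measure space, of triples consisting of a cube, a leaf, and a function $\rho(u)\geq0$ of bounded variation on $\R^n$. We require $\rho$ to vanish where the leaf is outside the cube. Integrating the measures $\rho\,du$ gives a measure on $X$, also denoted by $\nu$. We write $|\nu|$ for its mass, and $Z(\nu)$ for the integral over the family of the total variation $\Var\rho$. For example, the restriction of $m$ to a box is a standard family with flat leaves and finite $Z$.

Recall that for each unit vector $e$ the variations of $\rho$ along the lines parallel to $e$ integrate to at most $\Var\rho$. Conversely, $\Var\rho$ is at most the sum of these integrals over an orthonormal basis. Since $\rho$ has compact support, on almost every line it is bounded by its variation on that line.

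On a leaf, the gradient of a cut $\ell$ is close to the constant vector $\p_u\ell_0$. Choose an orthonormal basis all of whose vectors make the same acute angle with $\p_u\ell_0$. Along each of these directions $\ell$ increases at rate at least $1/C$. Arguing line by line, we obtain
\begin{equation}\label{eq:bv}
\int_{\{|\ell|\leq r\}}\rho\,du\leq Cr\Var\rho,\qquad \Var\big(\rho\,\mathbf 1_{\{\pm\ell>0\}}\big)\leq C\Var\rho .
\end{equation}

\begin{lemma}\label{lm:growth}
The image $\nu_k$ of a standard family $\nu$ after $k$ steps is a standard family, and
$$Z(\nu_k)\leq2^{-k}Z(\nu)+C|\nu| .$$
\end{lemma}

\begin{proof}
Consider one step. By \eqref{eq:bv}, splitting the densities according to the cells multiplies $Z$ by at most $C$.

On a leaf, the map $u\mapsto \mathrm{pr}_u\,\phi(u,g(u))$ has differential close to the $uu$-block of $d\phi_0$. It is therefore a diffeomorphism of $\R^n$, and its first and second derivatives and those of its inverse are bounded by $C$. So $\phi$ takes the leaf to a graph with first and second derivatives at most $C$. The transported density $\rho'$ satisfies $\Var\rho'\leq C(\Var\rho+\|\rho\|_{L^1})$.

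On an interval of length $1/\Lambda$, a non-negative function is bounded by its variation plus $\Lambda$ times its integral. Hence cutting $\rho'$ along the strips gives densities whose variations add up to at most $C(\Var\rho'+\Lambda\|\rho'\|_{L^1})$.

Finally, $b_w$ preserves the mass of a density and divides its variation by $\Lambda$. It divides the first and second derivatives of a graph by at least $\Lambda^2$, so the images are again leaves. Altogether
$$Z(\nu_{k+1})\leq \frac C\Lambda Z(\nu_k)+C|\nu|,$$
and the lemma follows when $\Lambda\geq2C$.
\end{proof}

\subsection{Stable and unstable manifolds}
The inverse of the $ss$-block of $(d\phi_0)^{-1}$ is the Schur complement of the $uu$-block of $d\phi_0$, so its norm is at most $C$. Thus $\phi^{-1}$ takes $\kappa$-Lipschitz graphs $\{u=g(s)\}$ to $C$-Lipschitz graphs, and $b_w^{-1}$ divides the Lipschitz constant of such a graph by $\Lambda^2$. It follows that the inverse branches preserve the class of $C$-Lipschitz graphs over the $s$-plane, and expand them by a factor of at least $\Lambda/C$.

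Almost every $x\in X$ determines an infinite sequence of branches. The graph transform of Hadamard and Perron, applied to this sequence, gives a smooth graph through $x$ whose successive images are contracted by a factor $C/\Lambda$ at each step. Its Lipschitz constant is at most $C/\Lambda^2$, because the first step is $b$. Let $W^s(x)$ be the part of this graph which lies over $[0,1]^n$. Applying the same construction to $F^{-1}$ gives $W^u(x)$. In particular, $F$ has $n$ negative and $n$ positive Lyapunov exponents almost everywhere.

Fix $C_1$ so that every cut varies by less than $r_k=(C_1/\Lambda)^k$ on the image of $W^s(x)$ under the first $k$ branches, for all $k\geq1$.

\begin{definition}
A point $x$ is \emph{$s$-good} if $|\ell(x_k)|>r_k$ for all $k\geq1$ and all cuts $\ell$ of the cube containing $x_k$. It is \emph{$u$-good} if it is $s$-good for $F^{-1}$.
\end{definition}

\begin{lemma}\label{lm:good}
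If $x$ is $s$-good, then $W^s(x)$ lies in the cube of $x$, and all its points follow the same branches as $x$. For every standard family $\nu$, the set of points which are not $s$-good has $\nu$-measure at most $C(Z(\nu)+|\nu|)/\Lambda$.
\end{lemma}

\begin{proof}
Let $y\in W^s(x)$, and let $y_k$ be its image under the first $k$ branches of $x$. For $k\geq1$ every cut has the same sign at $x_k$ and at $y_k$. In particular $u(y_1)\in(0,1)^n$, so $y$ lies in the same strip as $x$, and $y_1$ lies in the same cube as $x_1$.

Suppose that $y_k$ lies in the same cube as $x_k$, and let $b_w\circ\phi$ be the next branch of $x$. Then $y_k$ lies in the same cell as $x_k$, so $\phi(y_k)$ lies in the same cube as $\phi(x_k)$. Since $u(y_{k+1})\in(0,1)^n$, it also lies in the strip $P_w$. The first claim follows by induction.

By \eqref{eq:bv}, the measure of the points which are not $s$-good is at most $\sum_{k\geq1}Cr_kZ(\nu_k)$. Now apply Lemma \ref{lm:growth}.
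\end{proof}

In particular, in each cube all points outside a set of measure $C/\Lambda$ are both $s$-good and $u$-good. If $x$ is $s$-good, $y$ is $u$-good, and they lie in the same cube, then $W^s(x)\cap W^u(y)$ is a single point. We denote it by $[x,y]$.

The map $F$ preserves a smooth measure, its singular set is contained in finitely many hypersurfaces, and its branches and their inverses have bounded first and second derivatives. Hence the absolute continuity theorem of Katok and Strelcyn \cite[Part II]{KS86} applies: the holonomy along local stable manifolds, or along local unstable manifolds, between smooth transversals preserves null sets. Iterating until $W^s(x)$ or $W^u(y)$ becomes local gives the same statement for these manifolds. Consequently a null set meets almost every $W^u(y)$ in a null set, and the stable manifolds through the latter set form a null set. We record this as follows.

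\begin{itemize}
\item[(AC)] If $N\subset X$ is a null set, then $[x,y]\notin N$ for $m\times m$-almost every pair for which $[x,y]$ is defined.
\end{itemize}

\subsection{Ergodicity}
We use the argument of Hopf, see \cite{LW95}.

\begin{prop}\label{prop:ergodic}
A baker system is ergodic.
\end{prop}

\begin{proof}
Let $\psi$ be a continuous function on $X$, and let $\psi^\pm$ be the upper limits of its forward and backward Birkhoff averages. Then $\psi^+=\psi^-$ almost everywhere. By Lemma \ref{lm:good} and (AC),
$$\psi^+(x)=\psi^+([x,y])=\psi^-([x,y])=\psi^-(y)$$
for almost every pair for which $[x,y]$ is defined. Hence $\psi^+$ equals a constant $c_i$ at almost every $s$-good point of $Q_i$.

Suppose that $m(Q_i\cap R^{-1}Q_j)\geq1/K$. Then $Q_i\cap F^{-1}Q_j$ has the same measure. For large $\Lambda$ it contains a positive measure set of $s$-good points whose images are $s$-good, and so $c_i=c_j$. By connectedness all the $c_i$ are equal to one constant $c$.

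Now let $V\subset X$ be any box, and let $\nu=m|_V$. By Lemma \ref{lm:growth} we have $Z(\nu_{2k})\leq C|\nu|$ for large $k$. By Lemma \ref{lm:good}, at least half of $F^k(V)$ then consists of $s$-good points. So $\psi^+=c$ on at least half of $V$. Lebesgue's density theorem gives $\psi^+=c$ almost everywhere.
\end{proof}

\subsection{Quadrilaterals}
To rule out eigenfunctions of a flow we use the classical temporal distance function. Fix one cube $Q$, and consider pairs $x,y\in Q$ of points which are both $s$-good and $u$-good. For a function $g$ on $X$ set
$$\Delta g(x,y)=\sum_{k\in\Z}\Big(g(F^kx)+g(F^ky)-g(F^k[x,y])-g(F^k[y,x])\Big).$$
For $k>0$ the four points form two pairs on common stable manifolds, and for $k<0$ they form two pairs on common unstable manifolds. Hence for Lipschitz $g$ the terms with $k\neq0$ add up to at most $C\operatorname{Lip}(g)/\Lambda$ in absolute value.

\begin{prop}\label{prop:mixing}
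Let $r$ be a measurable function on $X$ such that the series $\Delta r$ converges for almost every pair. Then there are arbitrarily $C^\infty$-small functions $\rho$, compactly supported in the interior of $Q$, such that the equation
\begin{equation}\label{eq:eigen}
\xi\circ F=e^{i\lambda(r+\rho)}\,\xi
\end{equation}
has no measurable solution $\xi:X\to S^1$ for any real $\lambda\neq0$.
\end{prop}

\begin{proof}
Fix three disjoint closed cubes $U_0,U_1,U_2\subset(0,1)^n$. For $l=1,2$ choose a cut-off function $\chi_l$ supported in $(0,1)^n$, equal to $1$ near $U_l$ and to $0$ near the other two cubes. Set $\rho_l(u,s)=\chi_l(u)\chi_l(s)$. These choices depend only on $n$.

For large $\Lambda$, the pairs with $x\in U_l\times U_l$ and $y\in U_0\times U_0$ form a set of positive measure. For such a pair the points $[x,y]$ and $[y,x]$ are close to $U_l\times U_0$ and $U_0\times U_l$ respectively. So $\Delta\rho_j$ is within $C/\Lambda$ of $1$ if $j=l$, and within $C/\Lambda$ of $0$ otherwise.

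It follows that the support of the distribution of $(\Delta r,\Delta\rho_1,\Delta\rho_2)$ contains points $(a_0,a_1,a_2)$ and $(a_0',a_1',a_2')$ with $(a_1,a_2)$ and $(a_1',a_2')$ linearly independent. Hence there are arbitrarily small $\theta_1,\theta_2$ for which the numbers
$$a_0+\theta_1a_1+\theta_2a_2\qquad\text{and}\qquad a'_0+\theta_1a'_1+\theta_2a'_2$$
are linearly independent over the rationals. We take $\rho=\theta_1\rho_1+\theta_2\rho_2$.

Suppose that $\xi$ solves \eqref{eq:eigen}, and put
$$\Xi_k(x,y)=\frac{\xi(F^kx)\,\xi(F^ky)}{\xi(F^k[x,y])\,\xi(F^k[y,x])}.$$
Then $\Xi_k/\Xi_{-k}$ converges almost everywhere to $e^{i\lambda\Delta(r+\rho)}$ as $k\to\infty$. By Lusin's theorem, $\xi$ is uniformly continuous on a set of almost full measure. By (AC) and the invariance of $m$, the four points in $\Xi_k$ lie in this set for all pairs outside a set of small measure, uniformly in $k$. Therefore $\Xi_k\to1$ in measure as $k\to\pm\infty$.

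We conclude that $\lambda\Delta(r+\rho)\in2\pi\Z$ almost everywhere. If $\lambda\neq0$, both numbers above then lie in $(2\pi/\lambda)\Z$, which is a contradiction.
\end{proof}

\section{Bernoulli energy levels}\label{sec:proof}

\subsection{Placing the cubes}\label{sec:placing}
Let $\Sigma$ be an energy level. Fix $\tau$ and discs $D_j'\subset D_j$ as in Lemma \ref{lm:discs}, together with disjoint flow boxes $\iota_j:D_j\times(-\tau_0,\tau_0)^2\to M$, where $\tau_0<\tau/10$.

A \emph{site} is a point $v\in D_j$ of the lattice $\frac\delta{8n}\Z^{2n}$ which lies within $\delta$ of $D_j'$. To each site we will assign a frame $L_v\in U(n)$ and a time $t_v\in(-\tau_0,\tau_0)$. They determine a chart
$$\iota_v(x,t,h)=\iota_j(v+\delta L_vx,\ t_v+\delta t,\ \delta h)$$
and four cubes $\iota_v(Q^a\times\{(0,0)\})\subset\Sigma$. We only consider times for which all these cubes are disjoint. Let $X$ be their union, and let $R$ be the first return map of $\varphi_H^t$ to $X$. In the coordinates of the cubes, $R$ preserves Lebesgue measure.

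Every point of $D_j'$ is at distance less than $\delta/4$ from a site. So within time $\tau_0$ its orbit meets the \emph{core} of some cube, by which we mean the concentric open cube of half the size. In particular all return times are less than $2\tau$.

\begin{prop}\label{prop:placing}
There is a constant $K$ with the following property. For every $\eps>0$ and all small $\delta$, the frames can be chosen so that $R$ satisfies conditions (1) and (2) of Definition \ref{def:baker}, for any choice of the times $t_v$.
\end{prop}

\begin{proof}
In this proof all bounds are independent of $\delta$ and of the times. Whatever the frames are, the cubes of $v$ project to a ball $B_v\subset D_j$ of radius $C\delta$ around $v$. Call two distinct sites $v,w$ \emph{neighbors} if $B_v$ and $B_w$ are joined by an orbit segment of length at most $3\tau$, possibly of length zero.

By Lemma \ref{lm:discs}(2), two neighbors determine a unique holonomy map between their discs. It is defined on a ball of fixed radius and has bounded derivatives. We denote its differential at $v$ by $A_{vw}\in\mathrm{Sp}(2n)$. The same lemma shows that the number of neighbors of a site is bounded by a constant $N$, and that $R$ takes each point of a cube of $v$ to a cube of a neighbor of $v$.

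\emph{Choice of the frames.} Given $2N$ Lagrangian subspaces of $\R^{2n}$, a generic $L\in U(n)$ takes both coordinate planes $\R^n\times0$ and $0\times\R^n$ to planes transverse to all of them. The space of such $2N$-tuples is compact, so we can make all the angles larger than a fixed positive constant. We choose the frames one at a time in this way, using the planes transported from those neighbors whose frames are already chosen. As a result, for any two neighbors, all four $n\times n$ blocks of $L_w^{-1}A_{vw}L_v$ and of its inverse have bounded inverses.

\emph{Regularity.} Let $Q_i$ and $Q_l$ be cubes of neighbors $v$ and $w$, and let $\phi_{il}$ be the holonomy written in their coordinates. On a fixed neighborhood of the unit cube, $\phi_{il}$ is $O(\delta)$-close in $C^2$ to an affine map. Its linear part is $L_w^{-1}A_{vw}L_v$, up to the exchange of $u$ and $s$ in the source or the target. We extend $\phi_{il}$ to $\R^{2n}$ by cutting off the error.

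As the cuts of $Q_i$ we take the pullbacks by all the maps $\phi_{il}$ of the affine functions which define the facets of $Q_l$. Their number is bounded. The $u$-gradient of the affine part of a cut is a row of one of the four blocks, so it is bounded away from zero.

The cell of a point of $Q_i$ determines which cubes of the neighbors its orbit meets. The order in which it meets them does not depend on the point, because the flow boxes are disjoint and $\delta$ is small. Hence $R$ is given on each cell by a single map $\phi_{il}$. This shows that $R$ is $(K,\eps)$-regular, and the same argument applies to $R^{-1}$.

\emph{Connectedness.} For $p\in\Sigma$, let $I(p)$ be the set of cubes whose cores are met by the segment $\{\varphi_H^t(p):|t|<\tau\}$. This set is non-empty. For each cube, the set of points $p$ such that the cube belongs to $I(p)$ is open and non-empty. Since $\Sigma$ is connected, it suffices to show that any two cubes $Q_i,Q_l\in I(p)$ lie in the same component of the graph.

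Suppose that $Q_i$ is met first. Then a ball of radius $1/C$ in $Q_i$ flows into $Q_l$. The number of cells is bounded, so a subset of this ball of measure at least $1/C'$ lies in one cell. This subset passes through a single sequence of cubes on its way to $Q_l$. If $K\geq C'$, consecutive cubes of the sequence are joined by an edge.
\end{proof}

\subsection{Inserting the plugs}
The constant $K$ is now fixed. We fix $\eps$ and $\Lambda$ as required in Section \ref{sec:baker}, and only then let $\delta$ be small. From here on the constants may depend on $\Lambda$.

Let $\Psi(\Sigma_0)$ be the concatenation of two baker plugs, one in $\{t<-1\}$ and one in $\{t>1\}$. Choose a product $B$ of a ball in $\R^{2n}$ and a square in $\R^2$, both centered at the origin, whose interior contains the support of the isotopy and the four cubes. We call $\iota_v(B)$ the \emph{box} of the site $v$.

Color the lattice periodically, with a bounded number of colors, so that the boxes of two sites of the same color have disjoint projections to $D_j$. Assign to the colors times of order $\delta$ which are sufficiently far apart. Then all the boxes are disjoint. Define $\Psi_\delta=\iota_v\circ\Psi\circ\iota_v^{-1}$ on the box of each site $v$, and $\Psi_\delta=\mathrm{id}$ elsewhere. Set
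$$\Sigma_\delta=\Psi_\delta(\Sigma),\qquad H'_\delta=H\circ\Psi_\delta^{-1}.$$
The cubes lie between the two baker plugs of their box, so $X\subset\Sigma_\delta$.

\begin{lemma}\label{lm:return}
Almost every trajectory of $H_\delta'$ on $\Sigma_\delta$ meets $X$, and the first return map to $X$ agrees almost everywhere with the baker system $F=b\circ R\circ b$. The return time $r$ is integrable, and the series $\Delta r$ converges for almost every pair.
\end{lemma}

\begin{proof}
By Definition \ref{def:plug}, almost every trajectory leaves each box that it meets. If it enters a box outside the four cubes, it misses $X$ in that box and leaves along the same trajectory of $H$. If it enters over one of the cubes, it undergoes $b$, meets $X$, and undergoes $b$ again. Every trajectory of $H$ meets $X$, so the first two claims follow. The integral of $r$ is a constant multiple of the volume of $\Sigma_\delta$, and hence finite.

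For the last claim $\delta$ is fixed, and the constants may depend on it. The union $\p X$ of the boundaries of the cubes has codimension $2$ in $\Sigma_\delta$. So the points whose trajectories come within distance $d$ of $\p X$ during a unit of time form a set of measure $O(d)$. By the Borel--Cantelli lemma, almost every trajectory stays at distance at least $|t|^{-2}$ from $\p X$ at all large times $|t|$. By Birkhoff's theorem, for almost every $x$ the $k$-th return occurs at time $O(|k|)$, and $r(F^kx)=o(|k|)$.

The flow is smooth, so its differential at time $t$ is bounded by $Ce^{C|t|}$. It follows that for every $\eta>0$ and all large $|k|$, the function $r$ is smooth on the ball of radius $e^{-\eta|k|}$ around $F^kx$, with gradient at most $e^{\eta|k|}$. The same holds at $F^ky$ for almost every $y$. In the $k$-th term of $\Delta r$, the other two points are paired with $F^kx$ and $F^ky$ at distances at most $C2^{-|k|}$. Taking $\eta$ small, we see that the series converges.
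\end{proof}

\subsection{Deforming an energy level into a Bernoulli level}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lm:return} and Proposition \ref{prop:ergodic}, the flow of $H'_\delta$ on $\Sigma_\delta$ is ergodic. Near almost every point its return map and $F$ are both smooth, and hence equal. Since $r$ is integrable, the flow has $n$ positive and $n$ negative Lyapunov exponents. These properties are preserved by smooth reparametrizations.

Apply Proposition \ref{prop:mixing} to $r$ and to a cube $Q$ of a site $v$. In the chart $\iota_v$ we have $H'_\delta=H$ for $|t|<1$. Choose a function $\chi(t,h)$ supported in $\{0<t<1,\ |h|<1\}$ with $\delta\int\chi(t,0)\,dt=1$. Define
$$H_\delta=\frac{H'_\delta}{1+\rho(x)\chi(t,h)}$$
in the box of $v$, and $H_\delta=H'_\delta$ elsewhere. The flow of $H_\delta$ on $\Sigma_\delta$ has the same return map $F$, and its return time is $r+\rho$. An eigenfunction of this flow with a non-zero eigenvalue would give a solution of \eqref{eq:eigen}. So the flow is weakly mixing, and by Theorem \ref{thm:pesin} it is Bernoulli. This proves (1).

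We choose $\rho$ after $\delta$, so small that it has no effect on the estimates below. There are $O(\delta^{-2n})$ boxes. Each has diameter $O(\delta)$ and volume $O(\delta^{2n+2})$, and meets $\Sigma$ in a set of measure $O(\delta^{2n+1})$. In each box, $\Psi_\delta$ is the fixed diffeomorphism $\Psi$ conjugated by a dilation of ratio $\delta$, an isometry, and one of finitely many charts. Hence $\Psi_\delta^{\pm1}$ move points by $O(\delta)$, and have first derivatives $O(1)$ and second derivatives $O(\delta^{-1})$. This proves (2).

It remains to compare the flows, which agree outside the boxes. A trajectory can leave a box only through the side on which $t$ is largest. So in one crossing of a flow box $\iota_j$ it visits at most one box of each color, and during the time interval $[-T,T]$ it makes at most $C_T$ visits to boxes. Each visit displaces it by $O(\delta)$. Let $\theta(z)$ be the total time that the trajectory of $\Psi_\delta(z)$ spends in the boxes during this interval. Gronwall's inequality gives
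$$\sup_{|t|\leq T}\dist\big(\varphi^t_{H_\delta}(\Psi_\delta(z)),\,\varphi^t_H(z)\big)\leq C_T\,(\delta+\theta(z)).$$
By (2), the image of $\mu$ under $\Psi_\delta$ is uniformly comparable to the Liouville measure of $\Sigma_\delta$. The latter measure is invariant and gives the boxes total mass $O(\delta)$. Therefore $\int\theta\,d\mu=O(T\delta)$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
An energy level is oriented and carries a $2$-form of maximal rank, so it is almost contact. Conversely, by a theorem of McDuff \cite{Mc87}, a closed almost contact manifold $N$ of dimension $2n+1$ carries a closed $2$-form $\eta$ of maximal rank. Choose a $1$-form $\alpha$ with $\alpha\wedge\eta^n>0$. Then $\eta+d(h\alpha)$ is symplectic on $N\times(-c,c)$ for small $c>0$, where $h$ is the second coordinate. The hypersurface $N\times\{0\}$ is an energy level of $h$, and we apply Theorem \ref{thm:main} to it.
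\end{proof}

\end{document}
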